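\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{rem}[dfn]{Remark}
\numberwithin{equation}{section}

\def\proof{\par\medskip\noindent{\it Proof. }}
\def\qed{\hfill$\square$\par\bigskip}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\Sch{\mathbb{S}}
\def\p{\mathfrak{p}}
\def\cH{\mathcal{H}}
\def\cV{\mathcal{V}}
\def\cE{\mathcal{E}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\Ga{\Gamma}
\def\la{\lambda}
\def\eps{\epsilon}
\def\bs{\backslash}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{The cohomology with local coefficients of convex cocompact
hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
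Millson used closed totally geodesic submanifolds, equipped with parallel
sections, to construct cohomology of arithmetic hyperbolic manifolds. We prove
a converse which needs no arithmetic hypothesis. For every convex cocompact
hyperbolic manifold of infinite volume and dimension $n\geq 4$, and all large
$\ell$, these cycles freely span the homology in degree $n-1$ with coefficients
in the spherical harmonics of degree $\ell$. Under a condition on the closed
totally geodesic submanifolds, the analogous statement holds in each codimension
$p\leq \frac n2-1$. On a compact manifold we show that the harmonic forms
orthogonal to the cycles equidistribute as the highest weight grows. The proofs
rest on Ratner's classification of invariant measures.
\end{abstract}

\section{Introduction}

Let $W$ be an irreducible finite-dimensional representation of $G=SO_0(n,1)$
whose highest weight has $p\leq \frac n2$ nonzero entries. Millson \cite{M2}
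showed that deep congruence covers of the standard compact arithmetic hyperbolic
manifolds have cohomology with coefficients in $W$ exactly in the degrees from
$p$ to $n-p$. His classes come from closed totally geodesic submanifolds
carrying a parallel section. In this paper we ask when these cycles give
{\em all} of the homology in the extreme degree $n-p$. We will see that for
large weights this is a question of homogeneous dynamics, and that it can be
answered for manifolds with no arithmetic structure.

Throughout, $\Ga\subset G$ is a nontrivial torsion-free convex cocompact group
and $M=\Ga\bs\HH^n$. Thus $M$ is compact, or it has infinite volume and a
compact convex core. We fix an integer $p$ with
$$1\leq p\leq \tfrac n2-1 .$$
We let $W=W_\mu$ be the complex representation with highest weight
$$\mu=(b_1,\dots,b_p,0,\dots,0),\qquad b_1\geq\dots\geq b_p\geq 1,$$
and we put $b=b(\mu)=b_p$. The representation $W$ is self-dual.

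A {\em closed totally geodesic submanifold} of $M$ is an immersed manifold
$N=\Ga_N\bs\widetilde N$, where $\widetilde N\neq\HH^n$ is a totally geodesic
subspace whose stabilizer $\Ga_N$ in $\Ga$ acts cocompactly on it. The holonomy
group of its flat normal bundle will be denoted $\Theta_N$. If $N$ has
codimension $p$, the elements of $H_{n-p}(N,W)$ are the cycles of \cite{M2},
with the section twisted by orientations when $N$ is not orientable. If
moreover $\Theta_N\subset O(p)$ is finite, then (see \S\ref{cycles})
\begin{equation}\label{count}
H_{n-p}(N,W)\cong(\Sch_\mu\C^p\otimes\det)^{\Theta_N},
\end{equation}
where $\Sch_\mu$ is the Schur functor.

\begin{dfn}
The manifold $M$ satisfies condition $(C_p)$ if each of its closed totally
geodesic submanifolds of codimension at most $p$ has codimension exactly $p$
and finite normal holonomy.
\end{dfn}

Every $M$ satisfies $(C_1)$. Suppose that $M$ has infinite volume and satisfies
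$(C_p)$. Then its closed totally geodesic submanifolds of codimension $p$ are
maximal, so they are finite in number by a theorem of Lee and Oh \cite{LO}.

\begin{thm}\label{main}
Suppose that $M$ has infinite volume and satisfies $(C_p)$. Let
$N_1,\dots,N_k$ be its closed totally geodesic submanifolds of codimension $p$.
There are $b_0$ and $\varepsilon>0$ such that for all $\mu$ with
$b(\mu)\geq b_0$ we have
\begin{enumerate}
\item The natural map
$$\bigoplus_{i=1}^k H_{n-p}(N_i,W)\longrightarrow H_{n-p}(M,W)$$
is an isomorphism. Hence
$\dim H^{n-p}(\Ga,W)=\sum_i\dim(\Sch_\mu\C^p\otimes\det)^{\Theta_{N_i}}$.
\item In particular $H^{n-p}(\Ga,W)=0$ if $M$ has no closed totally geodesic
submanifold of codimension at most $p$.
\item The Laplacian on square integrable $W$-valued $p$-forms has kernel
isomorphic to $H_{n-p}(M,W)$ and has no spectrum in $(0,\varepsilon)$.
\end{enumerate}
\end{thm}

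For $p=1$ the representation $W_\ell=W_{(\ell,0,\dots,0)}$ is the space of
harmonic polynomials of degree $\ell$, and the theorem takes the following form.

\begin{cor}\label{hyper}
Let $M$ be any convex cocompact hyperbolic manifold of infinite volume and
dimension $n\geq4$. For large odd $\ell$, the dimension of $H^{n-1}(\Ga,W_\ell)$
is the number of closed totally geodesic hypersurfaces in $M$. For large even
$\ell$ it is the number of two-sided ones.
\end{cor}

\begin{rem}
The corollary is false for trivial coefficients. Bend a cocompact lattice of
$SO_0(n-1,1)$ slightly inside $G$, as in \cite{JM}. The resulting manifold has
$H_{n-1}(M,\C)\neq0$ and contains no closed totally geodesic hypersurface.
\end{rem}

Our second theorem applies to compact manifolds as well, arithmetic or not.

\begin{thm}\label{second}
Let $M$ be compact or of infinite volume.
\begin{enumerate}
\item Let $N_1,\dots,N_k$ be distinct closed totally geodesic submanifolds of
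codimension $p$ with finite normal holonomy. Then
$\bigoplus_iH_{n-p}(N_i,W)\to H_{n-p}(M,W)$ is injective once $b(\mu)$ is large.
\item Let $\omega_j$ be harmonic $W_{\mu_j}$-valued $p$-forms of $L^2$-norm one,
with $b(\mu_j)\to\infty$. Then every weak limit of the measures
$|\omega_j|^2\,dvol$ is a countable convex combination of the normalized volume
measures of closed totally geodesic submanifolds of codimension at most $p$ and,
if $M$ is compact, of $M$ itself.
\item Suppose also that $M$ is compact and satisfies $(C_p)$, and that each
$\omega_j$ is orthogonal to the harmonic forms dual to the totally geodesic
cycles of codimension $p$. Then $|\omega_j|^2\,dvol$ converges to the normalized
volume measure of $M$.
\end{enumerate}
\end{thm}

By the first statement, $\dim H^1(M,W_\ell)$ is unbounded for the standard
arithmetic examples. Cutting $M$ open and applying Theorem \ref{main} shows that
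one hypersurface detects all of this space except a part of bounded dimension.

\begin{cor}\label{lefschetz}
Let $M$ be compact, $n\geq4$, and let $S\subset M$ be an embedded closed totally
geodesic hypersurface. For large $\ell$ the kernel of
$H^1(M,W_\ell)\to H^1(S,W_\ell)$ is spanned by the classes dual to the cycles
carried by $S$ and by the finitely many closed totally geodesic hypersurfaces
disjoint from $S$.
\end{cor}

\begin{rem}
We do not prove that the cycles span when $M$ is compact, since we cannot rule
out the equidistributed forms of Theorem \ref{second}. The constant $b_0$ is not
effective. The method does not cover $n=2p+1$, where the group $SO_0(n-2p,1)$ has
no nontrivial unipotent elements.
\end{rem}

The closest earlier result is the Hodge type theorem of Bergeron, Millson and
Moeglin \cite{BMM}. They show that totally geodesic cycles span the cohomology of
compact congruence hyperbolic manifolds of simplest type in degrees less than
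$\frac n3$, and they also treat local coefficients. Their proof uses the theta
correspondence and Arthur's classification, so it needs a congruence lattice.
The nonvanishing of the class of an embedded hypersurface in a compact manifold
is treated in \cite{M1} and \cite{GS}.

In infinite volume, Mazzeo and Phillips \cite{MP} computed the $L^2$-cohomology
with trivial coefficients. Olbrich \cite{O} described $H^*(\Ga,W)$ by invariant
distributions on the limit set. The vanishing theorems of \cite{O} and \cite{Wa}
in degree $n-p$ require an upper bound on the critical exponent of $\Ga$, and
Theorem \ref{main} requires none. Kelmer, Khalil and Sarkar \cite{KKS} proved a
spectral gap at the critical exponent which is uniform over the representations
of $SO(n-1)$. The gap in Theorem \ref{main} lies instead at the cohomological
parameter $n-1-p$.

Here is the plan of the proof. A harmonic form determines a function $F$ on
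$\Ga\bs G$ (\S2). As $b\to\infty$ the measures $|F|^2dg$ lose no mass and become
invariant under $SO_0(n-2p,1)$. By Ratner's theorem their limits are then carried
by closed totally geodesic submanifolds, unless $M$ is compact (\S3). The cover
of $M$ belonging to such a submanifold of codimension at least $p$ has a spectral
gap independent of $\mu$, given $(C_p)$ (\S4). Finally, a form can have mass on
the submanifold only if it pairs nontrivially with one of its cycles (\S5).

We have borrowed several ideas. The lifting of eigenfunctions to $\Ga\bs G$ by
representation theory follows Silberman and Venkatesh \cite{SV}, and Silberman
\cite{Si} showed that degenerate parameters give extra invariance. Nelson and
Venkatesh \cite{NV} applied Ratner's theorem to limits of such lifts. The
convexity argument of \S3.2 is modelled on Donnelly and Xavier \cite{DX}, and \S4
depends on the Plancherel theorem of Bunke and Olbrich \cite{BO}.

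\section{Harmonic forms with local coefficients}

From now on we assume $b>n^2$. Constants denoted $C$ may depend on the manifolds
under discussion but never on $\mu$.

\subsection{The function attached to a harmonic form}

Let $e_1,\dots,e_{n+1}$ be the standard basis of $\mathbb{R}^{n,1}$, let
$o=e_{n+1}\in\HH^n$ and let $K=SO(n)$. For $1\leq a\leq n$ let $X_a$ be the
element of the Lie algebra which exchanges $e_a$ and $e_{n+1}$ and kills the
other basis vectors. Let $\p$ be the complex span of the $X_a$. The Lie algebra
acts on functions on $\Ga\bs G$ by right differentiation, and $*$ denotes the
formal adjoint. We put
$$m=n-2p\geq2,\qquad \tau=(b_1+1,\dots,b_p+1,0,\dots,0),\qquad c_0=p(n-1-p).$$
Let $L=SO_0(m,1)$ act on $e_{2p+1},\dots,e_{n+1}$, and put $\HH^m=L\cdot o$.

Let $T_i$ be the rotation group of the plane of $e_{2i-1},e_{2i}$. These circles
form a maximal torus of $K$, with coordinate weights $\eps_i$. Put
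$T=T_1\times\dots\times T_p$. The Casimir operator $\Omega_K$ of $K$ acts on the
$K$-type $V_\la$ of highest weight $\la$ by
$$c_K(\la)=\sum_i\la_i(\la_i+n-2i).$$
The Casimir operator $\Omega_G=\sum_aX_a^2+\Omega_K$ acts on $W$ by
$c(\mu)=\sum_ib_i(b_i+n+1-2i)$. We define
$$D=c(\mu)-\Omega_G .$$
This is a self-adjoint operator on $L^2(\Ga\bs G)$ which commutes with $G$.

We regard a $W$-valued $q$-form on $M$ as a $K$-map
$\omega:\bigwedge^q\p\otimes W^*\to C^\infty(\Ga\bs G)$. With the usual
admissible metric on $W$, its $L^2$-norm is the Hilbert--Schmidt norm of this
map. Kuga's Lemma \cite[Chapter II]{BW} says that $\Delta\omega=D\circ\omega$.

Let $Z_i$ be that one of $X_{2i-1}\pm\sqrt{-1}X_{2i}$ which has weight $-\eps_i$.
On functions of weight $k$ under $T_i$, the commutation relations of
$\mathfrak{so}(2,1)$ give
\begin{equation}\label{magnetic}
-X_{2i-1}^2-X_{2i}^2=k+Z_i^*Z_i=-k+Z_iZ_i^*.
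\end{equation}
Let $\cV\subset L^2(\Ga\bs G)$ be the space of $K$-highest weight vectors of
weight $\tau$. Put
$$\cQ=\{Z_1,\dots,Z_p,X_{2p+1},\dots,X_n\},\qquad
\cE(F)=\sum_{Q\in\cQ}\|QF\|^2 .$$
We call a $K$-type $\la$ {\em low} if $|\la_i|\leq1$ for $i>p$, and
$\la_i\leq\tau_i$ for $i\leq p$ with strict inequality for at least one
$i\leq p$.

\begin{lem}\label{low}
\begin{enumerate}
\item We have $D\geq b$ on the isotypic subspace of each low $K$-type.
\item For $q<p$ all $K$-types of $\bigwedge^q\p\otimes W^*$ are low. For $q=p$
all are low except for one copy of $V_\tau$.
\item On $\cV$ we have $D=\sum_{Q\in\cQ}Q^*Q-c_0$ and $D\geq0$.
\end{enumerate}
\end{lem}

\proof
Apply (\ref{magnetic}) to highest weight vectors. This gives
$-\sum_aX_a^2\geq\sum_i|\la_i|$ on the isotypic subspace of $\la$, so there
$$D\geq c(\mu)-\sum_i|\la_i|\,(|\la_i|+n-2i-1).$$
For $i\leq p$ the $i$-th summand increases with $\la_i$. It exceeds the $i$-th
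summand of $c(\mu)$ by $n-2i$ when $\la_i=b_i+1$, and falls short of it by $2b_i$
when $\la_i=b_i$. For $i>p$ and $|\la_i|\leq 1$ it is at most $n-2i$. Hence
$D\geq2b-n^2\geq b$ if $\la$ is low.

By the branching rule, a $K$-type $\la'$ of $W^*$ has $\la'_i\leq b_i$ for
$i\leq p$ and $\la'_i=0$ for $i>p$. Each such type occurs once. The highest
weights of $\bigwedge^q\p\otimes V_{\la'}$ are obtained by changing at most $q$
entries of $\la'$ by $\pm1$. This gives the second statement.

The formula in the third statement follows from (\ref{magnetic}) and the identity
$c_K(\tau)-c(\mu)=\sum_i\tau_i+c_0$. Positivity follows from the second statement
and Kuga's Lemma.
\qed

Let $\xi=u_1\wedge\dots\wedge u_p\otimes w$ be the unit highest weight vector of
this copy of $V_\tau$. Here $u_i\in\p$ has weight $\eps_i$ and $w$ has weight
$\mu$. By the lemma, the map $\omega\mapsto F=\omega(\xi)$ identifies the part of
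the spectrum below $b$ of $\Delta$ on $p$-forms with that of $D$ on $\cV$. We use
it to identify the space $\cH(M)$ of square integrable harmonic $p$-forms with
the kernel of $D$ on $\cV$. By Schur orthogonality, the image of $|F|^2dg$ on $M$
is a constant multiple of $|\omega|^2dvol$.

\subsection{Classes with compact support}\label{ends}

Suppose that $M$ has infinite volume, and let $\Sigma$ be its compact boundary at
infinity. Put $a_t=\exp(tX_n)$ and $A=\{a_t\}$. Let $P=K_0AU$ be the stabilizer
of $\lim_{t\to+\infty}a_to$, where $K_0=SO(n-1)$ and $U$ is unipotent. The part
of $\Ga\bs G$ lying over $\Sigma$ is a principal $P$-bundle, and we choose a
reduction of it to $K_0$. Then $(g,t)\mapsto ga_to$ identifies
$\Sigma\times[t_0,\infty)$ with a neighborhood of infinity in $M$, and $e^{-t}$
is a smooth boundary defining function.

Results like the next lemma are in \cite{MP} and \cite{O}. We include the short
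proof.

\begin{lem}\label{inject}
Harmonic projection $H^p_c(M,W)\to\cH(M)$ is injective.
\end{lem}

\proof
Let $W(k)\subset W^*$ be the subspace on which $a_t^{-1}$ acts by $e^{kt}$. Our
reduction grades the flat bundle on $\Sigma$ by these subspaces. A $q$-form on
$\Sigma$ with values in $W(k)$ pulls back to a form of pointwise norm
$O(e^{(k-q)t})$ on the end.

The flat differential on $\Sigma$ raises $k$ by at most one. The part which does
raise $k$ is algebraic. It is the differential of the complex
$\bigwedge^*\bar{\mathfrak u}^*\otimes W^*$, where $\bar{\mathfrak u}$ is the Lie
algebra opposite to that of $U$. By Kostant's theorem \cite{Ko}, the cohomology
of this complex in degree $n-p$ has $k=-b$. So if a closed $(n-p)$-form on
$\Sigma$ has top component in $W(k)$ with $k>-b$, we can remove that component by
subtracting an exact form. After finitely many steps the pullback has norm
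$O(e^{-(b+n-p)t})$, and so is square integrable.

Thus every class in $H^{n-p}(M,W^*)$ contains a square integrable closed form
$\gamma$. If $\alpha$ is closed, compactly supported and orthogonal to $\cH(M)$,
then it is an $L^2$-limit of differentials of compactly supported forms. Hence
$\int\alpha\wedge\gamma=0$ for all such $\gamma$, and $[\alpha]=0$ by Poincar\'e
duality.
\qed

\section{The invariance theorem}

\subsection{Integration by parts along $K$}

Let $Y_\alpha$ run through root vectors for those positive roots of $K$ which are
not roots of $SO(m)$. They kill $\cV$. Write $\Omega_K$ in a root basis and
normalize the $Y_\alpha$ suitably. On a vector of $K$-type $\la$ and of
$T\times SO(m)$-type $\beta$ we then have the standard formula
\begin{equation}\label{kostant}
\sum_\alpha Y_\alpha^*Y_\alpha=c_K(\la)-c_K(\beta).
\end{equation}
Here $c_K$ is the polynomial of \S2.1, evaluated at the highest weight $\beta$.

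\begin{lem}\label{key}
Let $F\in\cV$ lie in the spectral subspace of $D$ for the interval $[0,b)$.
\begin{enumerate}
\item For $i\leq p$ we can write $Z_iF=\sum_\alpha Y_\alpha^*F_\alpha$ with
$\sum_\alpha\|F_\alpha\|^2\leq b^{-1}\|Z_iF\|^2$.
\item Suppose $DF=\theta F$ and $a>2p$. Then we can write
$X_aF=R+\sum_\alpha Y_\alpha^*F_\alpha$, where $\|R\|^2\leq n\theta\|F\|^2$ and
$$\sum_\alpha\|\psi F_\alpha\|^2\leq b^{-1}\|\psi X_aF\|^2$$
for every bounded $K$-invariant function $\psi$.
\end{enumerate}
\end{lem}

\proof
The vector $F$ is smooth, since it is $K$-finite with bounded spectrum. The module
$\p\otimes V_\tau$ is multiplicity free. Its types are the dominant weights among
$\tau\pm\eps_j$ with $j\leq p$, together with $\tau'=\tau+\eps_{p+1}$. If $m=2$
there is also $\tau-\eps_{p+1}$, which we treat exactly like $\tau'$. The types
$\tau-\eps_j$ with $j\leq p$ are low. Since $D$ commutes with $G$, Lemma
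\ref{low} shows that they do not occur in $\p F$.

The function $Z_iF$ has $T\times SO(m)$-type $\tau-\eps_i$. On each of its
$K$-components the operator $\Box=\sum_\alpha Y_\alpha^*Y_\alpha$ is therefore a
scalar, at least $c_K(\tau)-c_K(\tau-\eps_i)\geq b$. We take
$F_\alpha=Y_\alpha\Box^{-1}Z_iF$. Then
$\sum\|F_\alpha\|^2=\<\Box^{-1}Z_iF,Z_iF\>$, and the first statement follows.

The function $X_aF$ has $T\times SO(m)$-type $\tau'$. Let $R$ be its component of
$K$-type $\tau'$. We have $c_K(\tau+\eps_j)-c_K(\tau')\geq b$ for $j\leq p$, so
we may take $F_\alpha=Y_\alpha\Box^{-1}(X_aF-R)$. This construction uses only the
action of $K$, so it commutes with multiplication by $\psi$.

It remains to bound $R$. Let $\omega$ be the eigenform with $\omega(\xi)=F$. It
factors through the projection $\mathrm{pr}$ onto $V_\tau$. Define a $K$-map
$$J:\p\otimes V_\tau\to L^2(\Ga\bs G),\qquad J(X\otimes v)=X\omega(v).$$
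Let $x=\sum x_aX_a$ be a unit vector of weight $\tau'-\tau$. Then
$\xi'=x\wedge\xi$ is a unit highest weight vector of weight $\tau'$. Writing
$\iota_a$ for contraction with $X_a$, we have
$$(d\omega)(\xi')=\sum_aX_a\,\omega(\iota_a\xi')+\omega(\partial\xi'),$$
where $\partial$ is a $K$-map built from the action of $\p$ on $W^*$. The last
term vanishes because $\tau'\neq\tau$. So $(d\omega)(\xi')=J(h)$, where
$h=\sum_aX_a\otimes\mathrm{pr}(\iota_a\xi')$ has type $\tau'$. Since
$\iota_a\xi'=x_a\xi$ for $a>2p$, we have $\|h\|\geq1$. By Schur's Lemma, the
square of the norm of $J$ on the type $\tau'$ is at most
$$\|(d\omega)(\xi')\|^2\leq\frac{\|d\omega\|^2}{\dim V_{\tau'}}
\leq\theta\,\frac{\dim V_\tau}{\dim V_{\tau'}}\,\|F\|^2\leq n\theta\|F\|^2 .$$
The last step holds because $V_\tau\subset\p\otimes V_{\tau'}$. Since
$X_aF=J(X_a\otimes\xi)$, this bounds $\|R\|^2$.
\qed

We will use the lemma through the following identity, valid whenever the
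$Y_\alpha$ kill $F'$:
\begin{equation}\label{parts}
\<\phi F',\,Y_\alpha^*F_\alpha\>=\<(Y_\alpha\phi)F',\,F_\alpha\>.
\end{equation}

\begin{dfn}
An almost harmonic sequence is a sequence of weights $\mu_j$ and of unit vectors
$F_j\in\cV$ with $DF_j=\theta_jF_j$, such that $b(\mu_j)\to\infty$ and
$\theta_j\to0$. A limit measure is a vague limit of a subsequence of the measures
$|F_j|^2dg$.
\end{dfn}

We usually drop the index $j$. By Lemma \ref{low}, the quantity
$\cE(F)=c_0+\theta$ stays bounded. Let $a>2p$, and let $\phi$ be a real smooth
function which is bounded together with its first derivatives. Then
\begin{equation}\label{flow}
\int(X_a\phi)|F|^2\,dg=-2\,\mathrm{Re}\,\<\phi F,X_aF\>
=O_\phi(b^{-1/2}+\theta^{1/2}),
\end{equation}
by Lemma \ref{key} and (\ref{parts}).

\subsection{Decay in the ends}

\begin{prop}\label{decay}
Suppose that $M$ has infinite volume. There is $t_1$ such that
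\begin{enumerate}
\item $\int_{t\geq t_1}|F_j|^2dg\to0$ for every almost harmonic sequence.
\item $\int_{t\geq t_1}e^{2nt}|F|^2dg\leq Cb^{-1}\|F\|^2$ for all $F\in\cH(M)$,
once $b$ is large.
\end{enumerate}
\end{prop}

\proof
In a half-space chart with height $y$, the function $t+\log y$ is smooth up to
the boundary. So $|dt|=1+O(e^{-t})$, and the Hessian of $t$ is the metric minus
$dt^2$, up to $O(e^{-t})$. The trace of this Hessian on an $m$-plane is at least
$m-1-O(e^{-t})$. After increasing $t_0$ we therefore have
$\sum_{a>2p}X_a^2t\geq\frac12$ for $t\geq t_0$. Put $t_1=t_0+1$.

Let $\psi=\psi(t)$ be smooth, nondecreasing, zero for $t\leq t_0$ and eventually
constant. Put $\phi_a=\psi^2X_at$. Then
$$\sum_{a>2p}X_a\phi_a\geq\tfrac12\psi^2,\qquad |Y_\alpha\phi_a|\leq C\psi^2 .$$
Taking $\psi=1$ for $t\geq t_1$ and using (\ref{flow}), we get the first
statement.

If $F$ is harmonic then $R=0$ in Lemma \ref{key}, and the same computation gives
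$$\|\psi F\|^2\leq Cb^{-1/2}\,\|\psi F\|\sum_{a>2p}\|\psi X_aF\|,$$
with $C$ independent of $\psi$. Now $\psi F\in\cV$ and $DF=0$, so integration by
parts gives
$$\cE(\psi F)=c_0\|\psi F\|^2+\bigl\|\,|d\psi|F\bigr\|^2 .$$
Choose $\psi$ fixed on $[t_0,t_1]$ and equal to $e^{nt}$ on $[t_1,t_2]$, with
$\psi'\leq n\psi$ for $t\geq t_1$. Then
$\|\psi X_aF\|\leq C(\|\psi F\|+\|F\|)$, with $C$ independent of $t_2$. For large
$b$ we conclude that $\|\psi F\|\leq Cb^{-1/2}\|F\|$. Now let $t_2\to\infty$.
\qed

\subsection{The application of Ratner's theorem}

For a closed totally geodesic submanifold $N$ put
$$\widetilde\cO_N=\Ga_N\bs\{g\in G:\ g\HH^m\subset\widetilde N\}.$$
This is a compact subset of $\Ga_N\bs G$. Let $\cO_N$ be its image in
$\Ga\bs G$. There are only countably many $N$, since each $\Ga_N$ is finitely
generated.

\begin{thm}\label{invariance}
Every limit measure $\nu$ is a compactly supported $L$-invariant probability
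measure. Almost every ergodic component of $\nu$ is of one of two kinds.
\begin{enumerate}
\item It is the Haar measure, and $M$ is compact.
\item It is supported on some $\cO_N$ and projects to the normalized volume
measure of $N$.
\end{enumerate}
\end{thm}

\proof
The first assertion follows from Proposition \ref{decay} and (\ref{flow}), since
the $X_a$ with $a>2p$ generate the Lie algebra of $L$. As $m\geq2$, the group $L$
is generated by unipotent elements. Ratner's theorem \cite{Ra} holds for
arbitrary discrete subgroups. It says that an ergodic component is the invariant
measure on a closed orbit $\Ga gL'$ of a closed connected group $L'\supset L$.
Here the orbit is compact.

The group $L$ fixes no point of $\HH^n$ or of its boundary, so neither does $L'$.
By \cite[\S4.4]{CG}, $L'$ preserves a totally geodesic subspace $\HH'$ and
induces its full connected isometry group. Being $L$-invariant, $\HH'$ contains
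$\HH^m$. If $\HH'=\HH^n$ we are in the first case. Otherwise we are in the
second, with $\widetilde N=g\HH'$.
\qed

\section{Cycles with local coefficients and their dual harmonic forms}

In this section $N$ is a closed totally geodesic submanifold of dimension
$d\geq m$, and $M_N=\Ga_N\bs\HH^n$. This manifold is convex cocompact of infinite
volume, so \S2 and \S3 apply to it. We write $\cV_N$ for its space $\cV$. Let $H$
be the stabilizer of $\widetilde N$ in $G$, and let $H_0=SO_0(d,1)\subset H$.

\subsection{The space of cycles}\label{cycles}

We recall a fact about Stiefel harmonics \cite{Ge}. Suppose that $k>2p$ and that
$\la$ has $p$ nonzero entries. Then the $SO(k-p)$-invariants in the
representation of $SO(k)$ of highest weight $\la$ form the representation
$\Sch_\la\C^p$ of
$$S(O(p)\times O(k-p))/SO(k-p)=O(p).$$
The isomorphism is the harmonic projection used in \cite{M2}.

Suppose that $d=n-p$ and that $\Theta_N$ is finite. Then $\Ga_N\cap H_0$ is a
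cocompact lattice in $H_0$, hence Zariski dense. The orientation character of $N$
is the determinant of its normal holonomy. So
$H_{n-p}(N,W)=(W^{H_0}\otimes\det)^{\Theta_N}$, which is (\ref{count}). Since
$\Sch_\mu\C^p\otimes\det=\Sch_\tau\C^p$, we obtain
\begin{equation}\label{count2}
H^p_c(M_N,W)\cong H_{n-p}(N,W)\cong(\Sch_\tau\C^p)^{\Theta_N}.
\end{equation}

\subsection{A spectral gap independent of the weight}

\begin{prop}\label{gap}
\begin{enumerate}
\item If $d<n-p$ then $D\geq\frac14$ on $\cV_N$.
\item Suppose that $d=n-p$ and that $\Theta_N$ is finite. Then there is
$\varepsilon_N>0$, independent of $\mu$, such that $D$ has no spectrum in
$(0,\varepsilon_N)$ on $\cV_N$. Moreover $H^p_c(M_N,W)\to\cH(M_N)$ is an
isomorphism.
\end{enumerate}
\end{prop}

\proof
For an irreducible representation $(\sigma,E)$ of $K_0$, let $I(\sigma,s)$ be the
space of smooth $f:G\to E$ with $f(gka_tu)=e^{-st}\sigma(k)^{-1}f(g)$. The
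unitary axis is $\mathrm{Re}\,s=\frac{n-1}2$. To its right, $I(\sigma,s)$ has a
unique irreducible quotient, the Langlands quotient. The operator $\Omega_G$ acts
on $I(\sigma,s)$ by $s(s-n+1)+\sum_i\sigma_i(\sigma_i+n-1-2i)$.

The type $\tau$ occurs in $I(\sigma,s)$ at most once, and only if
$|\sigma_i|\leq\tau_i$ for all $i$. In that case $D$ acts by
\begin{equation}\label{value}
(s-p)(n-1-p-s)+e(\sigma),
\end{equation}
where $e(\sigma)$ is a nonnegative integer which vanishes only if $\sigma$ has
highest weight $\tau$. Discrete series exist only for even $n$, and their
$K$-types have nonzero last entry \cite{Hi}. So they do not contain $\tau$. Hence
$D\geq(\frac{n-1}2-p)^2\geq\frac14$ on every tempered representation which
contains $\tau$.

We now use two results of Bunke and Olbrich \cite[\S\S9 and 11]{BO}, valid for
every convex cocompact group of infinite covolume.
\begin{itemize}
\item The space $L^2(\Ga_N\bs G)$ is the sum of a tempered representation and a
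discrete sum of Langlands quotients, with $s>\frac{n-1}2$ real.
\item Given an embedding of such a quotient, compose it with the quotient map and
evaluate at the identity. The resulting nonzero $\Ga_N$-invariant functional
$\eta$ on $I(\sigma,s)$ is a distribution on $G/P$ supported on the limit set.
\end{itemize}

Here the limit set is the round sphere $S^{d-1}=\partial\widetilde N$. After
conjugating we may assume that $\widetilde N$ contains the axis of $A$. Let $j$ be
the transversal order of $\eta$ along the sphere. Consider the sections which
vanish to order $j$ along $S^{d-1}$, modulo those which vanish to order $j+1$.
They form the representation $I'$ of $H$ induced from
$E\otimes\mathrm{Sym}^j\C^{n-d}$ with parameter $s'=s+j$. Then $\eta$ defines a
nonzero $\Ga_N$-invariant functional on $I'$, and hence a nonzero $H$-map
$$I'\longrightarrow C^\infty(\Ga_N\bs H)\subset L^2(\Ga_N\bs H).$$

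As an $H_0$-module, $I'$ is a finite sum of principal series with parameters
$(\sigma',s')$, and $s'>\frac{d-1}2$. The image of each summand is unitary, hence
semisimple. So it is zero or the Langlands quotient. By the classification of the
unitary dual of $SO_0(d,1)$ \cite{Hi}, a unitary Langlands quotient has
$s'\leq d-1$, and it has $s'\leq d-2$ unless $\sigma'$ is trivial. In particular
$s\leq d-1$. If $d<n-p$, then (\ref{value}) is at least $\frac12$. This proves the
first statement.

In the second case the same argument places the Langlands quotient in
$L^2((\Ga_N\cap H_0)\bs H_0)$. If $\sigma'$ is trivial, then $s'(d-1-s')$ is an
eigenvalue of the Laplacian on functions on a fixed compact cover of $N$. So there
is $\varepsilon'\in(0,1)$, depending only on $N$, such that
$$s\leq d-1-\varepsilon'\qquad\text{or}\qquad s=d-1,\ j=0 .$$
For the first alternative, (\ref{value}) is at least $\varepsilon'/2$. For the
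second it equals the integer $e(\sigma)$. This proves the gap.

We have also shown that the kernel of $D$ on $\cV_N$ comes from the single
Langlands quotient with $\sigma=\tau$ and $s=d-1$. So $\dim\cH(M_N)$ is at most
the dimension of the corresponding space of functionals $\eta$. Each such $\eta$
has $j=0$. It vanishes on the summands of $I'$ with $\sigma'$ nontrivial, and on
the others it factors through the trivial quotient, which is integration of
densities over $S^{d-1}$. So $\eta$ is a $\Theta_N$-invariant functional on
$E^{SO(d-1)}$. Since $n-1>2p$, this space is $\Sch_\tau\C^p$. Therefore
$$\dim\cH(M_N)\leq\dim(\Sch_\tau\C^p)^{\Theta_N}.$$
The last assertion now follows from (\ref{count2}) and Lemma \ref{inject}.
\qed

\subsection{Poincar\'e series}\label{poincare}

For $v\in\mathbb{R}^{n,1}$ let $v^\perp$ be its projection to the positive
definite orthogonal complement of the span of $\widetilde N$. Put
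$$q(g)=\sum_{a=2p+1}^{n+1}|(ge_a)^\perp|^2 .$$
This is a smooth proper function on $\Ga_N\bs G$ with zero set
$\widetilde\cO_N$. It is invariant under $SO(2p)\times SO(m)$. For $a>2p$ we have
$X_aq=4\,((ge_a)^\perp,(ge_{n+1})^\perp)$, so $|X_aq|\leq2q$.

Fix a smooth function $\varphi$ with values in $[0,1]$, equal to $1$ on $[0,1]$
and to $0$ on $[2,\infty)$. For $\delta>0$ put $\chi_\delta=\varphi(q/\delta)$.
Then
\begin{equation}\label{cutoff}
|X_a\chi_\delta|\leq C\cdot1_{\{\delta\leq q\leq2\delta\}}\qquad(a>2p),
\end{equation}
with $C$ independent of $\delta$.

Let $r$ be the distance to $N$ in $M_N$. For a function or form $f$ upstairs, let
$\cP_Nf=\sum_{\gamma\in\Ga_N\bs\Ga}\gamma^*f$. The injectivity radius of $M$ is
positive, and the set $\{r\leq r_0\}$ has volume $O(e^{(n-1)r_0})$. So
$\cP_N(e^{-2nr})$ is bounded, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{series}
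\|\cP_Nf\|\leq C\|e^{nr}f\| .
\end{equation}

\begin{lem}\label{dual}
\begin{enumerate}
\item Fix $\delta$. As $b\to\infty$ we have
$\|\cP_N((1-\chi_\delta)\Phi)\|=o(1)\|\Phi\|$, uniformly for $\Phi\in\cH(M_N)$.
\item For large $b$ the operator $\cP_N$ maps $\cH(M_N)$ to $\cH(M)$. It sends the
harmonic form dual to a class in $H_{n-p}(N,W)$ to the harmonic form dual to the
image of that class in $H_{n-p}(M,W)$.
\end{enumerate}
\end{lem}

\proof
On the end of $M_N$ the difference $r-t$ is bounded. So by Proposition
\ref{decay}, the norm of $e^{nr}\Phi$ outside a fixed compact set is
$o(1)\|\Phi\|$. By Theorem \ref{invariance}, a limit measure on $\Ga_N\bs G$ is
carried by bounded $L$-orbits. A plane $g\HH^m$ within bounded distance of
$\widetilde N$ lies in $\widetilde N$, so these orbits lie in $\widetilde\cO_N$.
Hence $\|e^{nr}(1-\chi_\delta)\Phi\|=o(1)\|\Phi\|$, and (\ref{series}) gives the
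first statement.

It follows that the series $\cP_N\Phi$ converges absolutely to a square integrable
form. We may differentiate it termwise in the sense of distributions, so it is
harmonic. Let $\alpha$ be a closed compactly supported $p$-form on $M_N$. By Lemma
\ref{low} we have $\Delta\geq b$ on $(p-1)$-forms, so the harmonic projection of
$\alpha$ is $\Phi=\alpha-d\beta$ with $\beta=\Delta^{-1}d^*\alpha$. For
$\psi=e^{n\min(r,r_0)}$, integration by parts gives
$$(b-n^2)\|\psi\beta\|^2\leq\mathrm{Re}\,\<d^*\alpha,\psi^2\beta\> .$$
Letting $r_0\to\infty$, we see that $e^{nr}\beta$ is square integrable. Hence
$\cP_N\Phi=\cP_N\alpha-d\,\cP_N\beta$ with $\cP_N\beta$ square integrable, so
$\cP_N\Phi$ is the harmonic projection of $\cP_N\alpha$. Finally,
$\alpha\mapsto\cP_N\alpha$ is Poincar\'e dual to the map
$H_{n-p}(M_N,W)\to H_{n-p}(M,W)$.
\qed

\section{The localization theorem}

\begin{thm}\label{local}
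Let $F_j$ be an almost harmonic sequence on $\Ga\bs G$ with limit measure $\nu$.
Then $\nu(\cO_N)=0$ in each of the following cases.
\begin{enumerate}
\item $N$ has codimension greater than $p$.
\item $N$ has codimension $p$ and finite normal holonomy, and $F_j$ is orthogonal
to $\cP_N\cH(M_N)$ for all large $j$.
\end{enumerate}
\end{thm}

\proof
We may assume $\dim N\geq m$, since otherwise $\cO_N$ is empty. By Proposition
\ref{gap}, in both cases $D$ has no spectrum on $\cV_N$ in a fixed interval
$(0,\varepsilon_N)$. In the first case $\cH(M_N)=0$, so in both cases $F_j$ is
orthogonal to $\cP_N\cH(M_N)$.

Lift $F=F_j$ and $\nu$ to $\Ga_N\bs G$, and call the lifted measure $\tilde\nu$.
It is locally finite, so
$$\kappa(\delta)=\tilde\nu\{0<q\leq2\delta\}$$
tends to zero with $\delta$. Fix $\delta$ and put $\chi=\chi_\delta$. The support
of $\chi$ is compact, so it maps to $\Ga\bs G$ with bounded multiplicity. Below,
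$o(1)$ refers to $j\to\infty$ with $\delta$ fixed, and $C$ does not depend on
$\delta$. We will prove that
\begin{equation}\label{goal}
\limsup_{j\to\infty}\|\chi F\|^2\leq C\kappa(\delta).
\end{equation}
The left side is at least $\tilde\nu(\widetilde\cO_N)$, so the theorem follows on
letting $\delta\to0$. We split $\chi F$ into three orthogonal parts.

\medskip\noindent{\it The part orthogonal to $\cV_N$.}
The function $\chi F$ is invariant under $SO(m)$ and is a highest weight vector of
weight $\tau$ for $SO(2p)$. By the branching rule, each of its $K$-types $\la$ has
$\la_i\geq\tau_i$ for $i\leq p$. Suppose that equality holds for all $i\leq p$.
Then the vectors of $T$-weight $\tau$ in $V_\la$ form the irreducible
$SO(m)$-module of highest weight $(\la_{p+1},\la_{p+2},\dots)$. This module must
be trivial, so $\la=\tau$.

Every other $K$-type of $\chi F$ therefore has $c_K(\la)-c_K(\tau)\geq b$. We have
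$Y_\alpha(\chi F)=(Y_\alpha\chi)F$, which is bounded in $L^2$. By (\ref{kostant}),
the part of $\chi F$ orthogonal to $\cV_N$ has norm $O_\delta(b^{-1/2})$.

\medskip\noindent{\it The part in $\cV_N$ with nonzero spectrum.}
Let $\Psi\in\cV_N$ have bounded spectrum. Use Lemma \ref{low} to expand both
$\<\chi F,D\Psi\>$ and $\<DF,\chi\Psi\>=\theta\<\chi F,\Psi\>$, and subtract. We
get
\begin{equation}\label{commutator}
\<\chi F,D\Psi\>=\theta\<\chi F,\Psi\>
+\sum_{Q\in\cQ}\<(Q\chi)F,Q\Psi\>-\sum_{Q\in\cQ}\<QF,(Q\chi)\Psi\> .
\end{equation}
The first term on the right is $o(1)\|\Psi\|$. So is the last sum, by Lemma
\ref{key} applied to $F$ and (\ref{parts}) with $F'=\Psi$. Also
$c_0\|\Psi\|^2\leq\cE(\Psi)$. Hence
\begin{equation}\label{bound}
|\<\chi F,D\Psi\>|\leq B\,\cE(\Psi)^{1/2}\qquad\text{with } B=O_\delta(1).
\end{equation}

If the spectrum of $\Psi$ lies in $[0,b)$ we can do better. For $Q=Z_i$, apply
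Lemma \ref{key} to $\Psi$ and (\ref{parts}) with $F'=F$. This shows that
$\<(Z_i\chi)F,Z_i\Psi\>=o(1)\|Z_i\Psi\|$. For $Q=X_a$, (\ref{cutoff}) gives
$\limsup\|(X_a\chi)F\|^2\leq C\kappa(\delta)$. So for such $\Psi$ the bound
(\ref{bound}) holds with $B=C\kappa(\delta)^{1/2}+o(1)$.

Now let $\Psi$ be the projection of $\chi F$ to the spectral subspace of $\cV_N$
for a bounded interval $I\subset[\varepsilon_N,\infty)$. Then
$\<\chi F,D\Psi\>=\<D\Psi,\Psi\>$ and
$\cE(\Psi)\leq(1+c_0/\varepsilon_N)\<D\Psi,\Psi\>$. So (\ref{bound}) gives
$$(\inf I)\,\|\Psi\|^2\leq\<D\Psi,\Psi\>\leq(1+c_0/\varepsilon_N)\,B^2 .$$
Take $I=[b,b']$ and let $b'\to\infty$. We find that the part of $\chi F$ with
spectrum in $[b,\infty)$ has norm $o(1)$. Taking $I=[\varepsilon_N,b)$, we find
that the part with spectrum in this interval has squared norm at most
$C\kappa(\delta)+o(1)$.

\medskip\noindent{\it The harmonic part.}
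Let $\Phi$ be the projection of $\chi F$ to $\cH(M_N)$. Unfolding, and using
$\<F,\cP_N\Phi\>=0$ on $\Ga\bs G$, we have
$$\|\Phi\|^2=\<\chi F,\Phi\>=\<F,\cP_N(\chi\Phi)\>
=-\<F,\cP_N((1-\chi)\Phi)\> .$$
By Lemma \ref{dual} this is $o(1)\|\Phi\|$. Hence $\|\Phi\|=o(1)$, and
(\ref{goal}) is proved.
\qed

\section{The spanning theorem}

We can now prove the statements of the Introduction.

\medskip\noindent{\it Proof of Theorem \ref{second}.}
The forms $\omega_j$ give an almost harmonic sequence with $\theta_j=0$. By
Theorem \ref{local}, a limit measure gives no mass to the countable union of the
$\cO_N$ with $N$ of codimension greater than $p$. Theorem \ref{invariance} now
gives the second statement. Under the hypotheses of the third statement,
Proposition \ref{gap} and Lemma \ref{dual} show that Theorem \ref{local} applies
to every $N$. So every limit measure is the Haar measure.

Suppose that the first statement fails. By Proposition \ref{gap} and Lemma
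\ref{dual}, there are weights with $b\to\infty$ and forms
$\Phi_i\in\cH(M_{N_i})$ such that
$$\max_i\|\Phi_i\|=1,\qquad\sum_i\cP_{N_i}\Phi_i=0 .$$
After passing to a subsequence and renumbering, we may assume that $\|\Phi_1\|=1$
and that $|\Phi_1|^2dg$ converges to a probability measure $\nu_1$ on
$\widetilde\cO_{N_1}$.

Consider the covering $\pi:\coprod_i\Ga_{N_i}\bs G\to\Ga\bs G$. Call a point of
$\widetilde\cO_{N_1}$ {\em multiple} if some other point of
$\coprod_i\widetilde\cO_{N_i}$ has the same image. The $m$-plane of a multiple
point lies in $\widetilde N_1\cap\gamma\widetilde N_i$ for some
$\gamma\widetilde N_i\neq\widetilde N_1$. The fiber product of two compact
immersed submanifolds is compact. So this intersection defines a closed totally
geodesic submanifold of $M_{N_1}$, of codimension greater than $p$. By Theorem
\ref{local} for the manifold $M_{N_1}$, the multiple points form a $\nu_1$-null
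set.

Choose a point $x$ in the support of $\nu_1$ which is not multiple. Take $\delta$
and a neighborhood $O$ of $x$ so small that $O$ is the only sheet over $\pi(O)$
which meets the supports of the cutoff functions $\chi_\delta$. On $\pi(O)$ the
function $\sum_i\cP_{N_i}(\chi_\delta\Phi_i)$ then equals $\chi_\delta\Phi_1$, so
its norm does not tend to zero. But this function equals
$-\sum_i\cP_{N_i}((1-\chi_\delta)\Phi_i)$, which tends to zero by Lemma
\ref{dual}. This is a contradiction.
\qed

\noindent{\it Proof of Theorem \ref{main}.}
As in the proof of Proposition \ref{gap}, the tempered part of $L^2(\Ga\bs G)$
contributes no spectrum below $\frac14$. So the spectrum of $\Delta$ on $p$-forms
below $\frac14$ is spanned by eigenforms.

We claim that there is $\varepsilon>0$ such that, for large $b$, no nonzero
eigenform with eigenvalue in $[0,\varepsilon)$ is orthogonal to
$\sum_i\cP_{N_i}\cH(M_{N_i})$. Otherwise there would be an almost harmonic
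sequence orthogonal to these spaces. By $(C_p)$ and Theorem \ref{local}, its limit
measures would give no mass to any $\cO_N$. Since $M$ is not compact, this
contradicts Theorem \ref{invariance}. The claim follows.

An eigenform with nonzero eigenvalue is orthogonal to all of $\cH(M)$. So there is
no spectrum in $(0,\varepsilon)$. Applying the claim to harmonic forms, we get
$\cH(M)=\sum_i\cP_{N_i}\cH(M_{N_i})$. By Proposition \ref{gap} and Lemma
\ref{dual}, the composition
$$\bigoplus_iH_{n-p}(N_i,W)\longrightarrow H_{n-p}(M,W)\cong H^p_c(M,W)
\longrightarrow\cH(M)$$
is therefore onto. The first arrow is injective by Theorem \ref{second}, and the
last is injective by Lemma \ref{inject}. Hence both are isomorphisms. Finally,
$H^{n-p}(\Ga,W)$ is dual to $H_{n-p}(M,W)$, so (\ref{count}) gives the dimension
formula.
\qed

\noindent{\it Proof of Corollaries \ref{hyper} and \ref{lefschetz}.}
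For $p=1$ the group $\Theta_N$ is trivial if $N$ is two-sided and is $\{\pm1\}$
otherwise. The element $-1$ acts on the line $\Sch_\ell\C\otimes\det$ by
$(-1)^{\ell+1}$. This gives Corollary \ref{hyper}.

The kernel in Corollary \ref{lefschetz} is the image of
$H^1_c(M-S,W_\ell)\cong H_{n-1}(M-S,W_\ell)$. Cut $M$ along $S$. Each component
is compact with totally geodesic boundary, so it is the convex core of a convex
cocompact manifold of infinite volume. A closed totally geodesic hypersurface of
that manifold lies in the core. It is therefore a boundary component or disjoint
from the boundary. Now apply Theorem \ref{main} to each component.
\qed

\end{document}
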